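\documentclass[leqno,12pt]{amsart}
\usepackage{amsthm,amssymb,mathtools,stmaryrd}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Main Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\LL}{\mathbb L}
\newcommand{\Alg}{\mathbb A}
\newcommand{\suc}{\operatorname{succ}}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\bv}[1]{\llbracket #1\rrbracket}

\begin{document}

\title{Ulam's Problem on Projective Hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ulam asked whether for each $n$ there is a separable metric space whose Borel sets generate exactly $n$ classes under projection and complementation. We prove that a negative answer is consistent with $\ZFC$. After iterating a version of Laver forcing, the projective hierarchy of every uncountable separable metric space is infinite. This also answers Miller's question of whether every uncountable separable metric space can have a projective set which is not Borel. If the ground model is $L$, then in addition the traces of the classical projective sets on any uncountable set of reals have unbounded complexity.
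\end{abstract}

\maketitle

\section{Introduction}\label{SectIntro}

Let $X$ be a separable metric space. A subset of a finite power of $X$ is called $\Sigma^X_0$, and also $\Pi^X_0$, if it is Borel in that power. A set $A\subseteq X^m$ is $\Sigma^X_{n+1}$ if
\[A=\{\bar x\in X^m:\exists \bar y\in X^k\ (\bar x,\bar y)\in B\}\]
for some $k<\omega$ and some $\Pi^X_n$ set $B\subseteq X^{m+k}$, and it is $\Pi^X_{n+1}$ if its complement is $\Sigma^X_{n+1}$. The sets obtained in this way are the {\em $X$-projective} sets. Note that the quantifiers range over $X$ and not over its completion. The {\em projective order} of $X$ is the least $n$ such that all $X$-projective sets are $\Sigma^X_n$, and it is $\omega$ if there is no such $n$. Countable spaces have order $0$ and uncountable Polish spaces have order $\omega$.

Ulam \cite{Ul60} asked whether all the intermediate values occur. He phrased the problem in terms of countable families of abstract sets; the formulation above is due to Miller \cite{Mi90}, who gave partial answers by constructing consistent examples of spaces with a short hierarchy. Uncountable spaces of order $0$ are easy to obtain consistently. If Martin's Axiom holds and $|X|<2^{\aleph_0}$, then every subset of every $X^m$ is Borel \cite{MS70}. In the other direction, Miller \cite{Mi79} showed that the {\em Borel} hierarchy can have length $\omega_1$ on all uncountable spaces at once. For the projective hierarchy even the first step of such a result was left open. Alongside Ulam's problem, Miller's list \cite{Mi93} asks whether it is consistent that every uncountable $X$ has an $X$-projective set which is not Borel.

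In this article we answer Miller's question, and we show that a positive solution to Ulam's problem cannot be given in $\ZFC$ for any $n\geq 1$. Let $\PP_{\omega_2}$ be the countable support iteration of length $\omega_2$ of Laver forcing with successor sets of positive upper density, which is defined in \S\ref{SectLaver}.

\begin{maintheorem}\label{Main1}
Assume $\CH$. In any generic extension by $\PP_{\omega_2}$, for every uncountable separable metric space $X$ and every $n<\omega$ there is an $X$-projective subset of $X$ which is not $\Pi^X_n$. In particular, every separable metric space has projective order $0$ or $\omega$, according to whether it is countable or not.
\end{maintheorem}

Thus the existence of an uncountable space of finite projective order is independent of $\ZFC$. There is a second natural way to define projective subsets of a set of reals, namely by taking traces of the classical projective sets. Over $L$, the same forcing makes this hierarchy infinite as well.

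\begin{maintheorem}\label{Main2}
In any generic extension of $L$ by $\PP_{\omega_2}$, for every uncountable $X\subseteq 2^\omega$ and every $n<\omega$ there is a projective set $C\subseteq 2^\omega$ such that $C\cap X\neq D\cap X$ for all $\mathbf\Pi^1_n$ sets $D$.
\end{maintheorem}

The proof of Main Theorem \ref{Main1} depends on the size of $X$. A set of size $\aleph_1$ is mapped by a Borel function onto all the reals of some intermediate model (\S\ref{SectLaver}), so its hierarchy is infinite there. The Borel sets added later might shorten the hierarchy again, as happens when one forces Martin's Axiom. We rule this out by showing that the forcing relation for formulas of a fixed level has bounded complexity (\S\ref{SectDef}). For this we adapt a technique that Aguilera and Switzer \cite{AS23} applied to Cohen and Sacks forcing, in which a forced statement is rewritten using alternating quantifiers over countable index sets, conditions and names, all coded by reals. Sets of size $\aleph_2$ turn out to have Borel maps onto the reals of the final model (\S\ref{SectLarge}). Miller \cite{Mi83} proved this, with continuous maps, for the iterated Sacks model. We use his reflection argument, and replace the fusion of perfect trees by a game played with finitely additive measures.

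\section{Preliminaries}\label{SectPrelim}

Every separable metric space is Borel isomorphic to a subset of $2^\omega$, and Borel isomorphisms preserve the classes $\Sigma^X_n$ and $\Pi^X_n$. We therefore consider only sets $X\subseteq 2^\omega$. We write $\HC$ for the set of hereditarily countable sets and $\langle\cdot,\cdot\rangle$ for recursive pairing bijections on $\omega$ and on $2^\omega$. Borel sets and functions are reinterpreted in outer models by means of their codes, whereas $X$ is never reinterpreted. In particular an $X$-projective set remains $X$-projective in every outer model.

The following classes let us treat both main theorems together.

\begin{definition}
Let $X\subseteq 2^\omega$ and let $Z$ be a Polish space. A set $D\subseteq Z$ is $\Gamma_0(X)$ if it is Borel. It is $\Gamma_{n+1}(X)$ if
\[D=\{z\in Z:\forall \bar x\in X^m\ \forall w\in 2^\omega\ (z,\bar x,w)\notin E\}\]
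for some $m\geq 0$ and some $\Gamma_n(X)$ set $E\subseteq Z\times (2^\omega)^{m+1}$.
\end{definition}

Such a set has a {\em description} in $\HC$, consisting of a Borel code and the lengths of the $n$ quantifier blocks. Each $\Pi^X_n$ set is the trace of a $\Gamma_n(X)$ set on a power of $X$. Taking $m=0$ throughout, each $\mathbf\Pi^1_n$ set is $\Gamma_n(\emptyset)$.

Complicated $X$-projective sets will come from the next lemma. Rec{\l}aw used the same diagonalization for the Borel hierarchy, see \cite{Mi95}.

\begin{lemma}\label{diagonal}
Suppose that a Borel function $g:2^\omega\to2^\omega$ maps $X$ onto $2^\omega$, and let $\theta(x,c)$ be a formula in the language of $(\HC,\in,X)$. Then there is an $X$-projective set $A\subseteq X$ such that for all $c\in 2^\omega$,
\[A\neq\{x\in X:(\HC,\in,X)\models\theta(x,c)\}.\]
\end{lemma}

\begin{proof}
Let $A=\{x\in X:(\HC,\in,X)\models\neg\theta(x,g(x))\}$. For a given $c$, the two sets differ at any $x\in X$ with $g(x)=c$.

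By coding hereditarily countable sets by reals, we can define $A$ from Borel relations and the predicate $X$ using connectives and quantifiers over $2^\omega$. Replace each quantified real $w$ by $g(y)$, with $y$ ranging over $X$, and each subformula $t\in X$ by $\exists y\in X\,(y=t)$. The prenex form of the result shows that $A$ is $X$-projective.
\end{proof}

By a {\em candidate} we mean a countable transitive model of a fixed, sufficiently large finite fragment of $\ZFC$. Elementary submodels are taken in some large $V_\chi$ satisfying this fragment. Conditions are identified with the corresponding elements of the Boolean completion.

\section{Laver Forcing with Positive Density}\label{SectLaver}

For $\ell<\omega$ let $H_\ell$ be the finite set of all functions from $2^\ell$, the set of binary strings of length $\ell$, to $2$. Put $H=\bigcup_\ell H_\ell$ and $\Omega=H^\omega$. For $h\in H_\ell$ and $x\in 2^\omega$ we write $h(x)$ for $h(x\res\ell)$. The {\em upper density} of $Y\subseteq H$ is
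\[d(Y)=\limsup_{\ell\to\infty}\frac{|Y\cap H_\ell|}{|H_\ell|}.\]
A condition in $\LL$ is a tree $T\subseteq H^{<\omega}$ with a stem such that for every $s\in T$ extending the stem, the set $\suc_T(s)=\{h:s^\frown h\in T\}$ has positive upper density. The order is inclusion. This is an instance of Laver forcing \cite{La76} relative to an ideal, see \cite{Gr87}.

We reserve the word {\em node} for elements of $T$ which extend or equal the stem. If $s$ is a node, then $T_s$ consists of the elements of $T$ comparable with $s$. An extension of $T$ is {\em pure} if it has the same stem. The forcing is separative, and a generic filter consists of those $T$ which have the generic sequence $r\in\Omega$ as a branch. With $r$ we associate the Borel function $g_r:2^\omega\to2^\omega$ given by
\[g_r(x)(i)=\limsup_{j\to\infty}\ r(\langle i,j\rangle)(x).\]
Our reason for using $\LL$ is the following property.

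\begin{theorem}\label{onto}
If $X\in V$ is an uncountable subset of $2^\omega$ and $r$ is $\LL$-generic over $V$, then $g_r[X]=2^\omega\cap V[r]$.
\end{theorem}

We first verify two standard properties of Laver-type forcing, in the form in which they are used later.

\begin{lemma}\label{pure}
Let $T\in\LL$ and let $D\subseteq\LL$ be open. Then $T$ has a pure extension $S$ such that either no extension of $S$ is in $D$, or every branch of $S$ passes through a node $s$ with $S_s\in D$. Consequently, any element of the completion of $\LL$ is decided by a pure extension of $T$.
\end{lemma}

\begin{proof}
Call a node $s$ {\em ready} if $T_s$ has a pure extension satisfying the second alternative. If the ready immediate successors of $s$ form a set of positive upper density, then the union of their witnesses shows that $s$ is ready. So if the stem is not ready, deleting all ready nodes and their extensions leaves a pure extension $S$ of $T$. No $R\leq S$ is in $D$, as the stem of such an $R$ would be ready.

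For the last assertion let $D=\{R:R\leq b\}$. The first alternative gives $S\leq\neg b$. The second asserts that a certain tree is wellfounded, so it applies to the generic branch too, and gives $S\leq b$.
\end{proof}

\begin{lemma}\label{candidate}
Let $M$ be a candidate and $T\in\LL\cap M$. There is $S\leq T$ such that every branch of $S$, in any generic extension, is $\LL^M$-generic over $M$. In particular $\LL$ is proper.
\end{lemma}

\begin{proof}
List the open dense sets of $M$ as $D_0,D_1,\dots$. We construct pure extensions $T=S^0\geq S^1\geq\cdots$ and antichains $F_n$ of nodes meeting every branch of $S^n$, such that $S^n_s\in M$ for $s\in F_n$. Let $F_0$ consist of the stem. For each immediate successor $t$ of a node in $F_n$, replace $S^n_t$ by a pure extension obtained by applying Lemma \ref{pure} to $D_n$ inside $M$. This defines $S^{n+1}$. Let $F_{n+1}$ consist of the minimal nodes $s$ which extend such a $t$ and satisfy $S^{n+1}_s\in D_n$.

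Each successor set changes only finitely often, so $S=\bigcap_nS^n$ is a condition. By absoluteness of wellfoundedness, for every branch $r$ of $S$ the set $\{R\in\LL\cap M:r\in[R]\}$ meets each $D_n$. It is a filter, because for any $R,R'$ there are densely many conditions which are contained in $R\cap R'$ or have their stem outside $R\cap R'$.
\end{proof}

Say that $x\in2^\omega$ is {\em free for} $T$ if for each node $s$ of $T$ and each $i<2$ the set $\{h\in\suc_T(s):h(x)=i\}$ has positive upper density.

\begin{lemma}\label{free}
For each $T\in\LL$, all but countably many reals are free for $T$. If $x$ is free for $T$ and $z\in2^\omega$, then some extension of $T$ forces $g_{\dot r}(\check x)=\check z$.
\end{lemma}

\begin{proof}
Suppose that freeness fails at the node $s$ for $k$ distinct reals $x_1,\dots,x_k$. Then, apart from a set of density zero, all $h\in\suc_T(s)$ take the same values at $x_1,\dots,x_k$. For large $\ell$ the strings $x_j\res\ell$ are distinct, so $d(\suc_T(s))\leq2^{-k}$. Hence each node accounts for only finitely many reals.

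For the second assertion, at each node of length $\langle i,j\rangle$ keep only the successors $h$ with $h(x)=z(i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{onto}]
Let $T$ be a condition and $\dot y$ a name for an element of $2^\omega$. Working upwards one level at a time, replace the part of the tree above each node $s$ of length $\langle i,j\rangle$ by a pure extension which decides $\dot y(i)$, say with value $v(s)$. Each successor set is shrunk finitely many times, so the result is a condition $S\leq T$. By Lemma \ref{free} some $x\in X$ is free for $S$. At each node $s$ of $S$ keep only the successors $h$ with $h(x)=v(s)$. The resulting condition forces $g_{\dot r}(\check x)=\dot y$.
\end{proof}

For an ordinal $\lambda$, let $\PP_\lambda$ be the countable support iteration of $\LL$ of length $\lambda$, let $\BB_\lambda$ be its completion, and let $\bar r=\langle r_\alpha:\alpha<\lambda\rangle$ be the generic sequence. We use the following general facts about proper iterations, for which see \cite{Ab10,Go93}.
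\begin{enumerate}
\item[(a)] A condition $p$ is in the generic filter $G$ if and only if $r_\alpha$ is a branch of $p(\alpha)^{G_\alpha}$ for every $\alpha$ in its support.
\item[(b)] In $V[G_\alpha]$ the quotient $\PP_{\alpha+\beta}/G_\alpha$ is equivalent to the $\PP_\beta$ of that model.
\item[(c)] If $\lambda$ has uncountable cofinality, then every real of $V[G_\lambda]$ lies in $V[G_\alpha]$ for some $\alpha<\lambda$.
\item[(d)] Under $\CH$, the forcing $\PP_{\omega_2}$ is $\aleph_2$-cc and forces $2^{\aleph_0}=\aleph_2$. Moreover $\CH$ holds in $V[G_\alpha]$ for each $\alpha<\omega_2$, and every set of $\aleph_1$ reals belongs to one of these models.
\end{enumerate}

\section{The Complexity of the Forcing Relation}\label{SectDef}

The goal of this section is a bound on the complexity of what $\PP_{\omega_2}$ forces about $\Gamma_n(X)$ sets. The important point is that the formula below depends on $n$ alone.

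\begin{theorem}\label{definable}
For every $n<\omega$ there is a formula $\theta_n(z,c)$ with the following property. Let $X\subseteq2^\omega$ and suppose that $p\in\PP_{\omega_2}$ forces $\dot D$ to be a $\Gamma_n(\check X)$ subset of $2^\omega$. Then there are a nonzero $a\leq p$ in $\BB_{\omega_2}$ and $c\in2^\omega$ such that for all $z\in2^\omega$,
\[a\Vdash\check z\in\dot D\quad\Longleftrightarrow\quad(\HC,\in,X)\models\theta_n(z,c).\]
\end{theorem}

Before proving it we draw the two consequences that we need.

\begin{corollary}\label{small}
The conclusion of Main Theorem \ref{Main1} holds for all $X\subseteq2^\omega$ of size $\aleph_1$.
\end{corollary}

\begin{proof}
Fix $n$, choose $\delta<\omega_2$ with $X\in V[G_\delta]$, and let $W=V[G_{\delta+1}]$. By Theorem \ref{onto} we can apply Lemma \ref{diagonal} in $W$ to $X$ and $\theta_n$. Let $A\in W$ be the resulting set. It is still $X$-projective in $V[G]$. Suppose that it is $\Pi^X_n$ there. By (b), some $p\in\PP_{\omega_2}^W$ forces over $W$ that $\check A=\dot D\cap\check X$ for a $\Gamma_n(\check X)$ set $\dot D$. Take $a$ and $c$ as in Theorem \ref{definable}, applied in $W$. For $x\in X$ we have $x\in A$ if and only if $a\Vdash\check x\in\dot D$, if and only if $(\HC^W,\in,X)\models\theta_n(x,c)$. This contradicts the choice of $A$.
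\end{proof}

\begin{proof}[Proof of Main Theorem \ref{Main2}]
We may assume that $n\geq1$ and, by passing to a subset, that $|X|=\aleph_1$. Choose a successor ordinal $\delta<\omega_2$ such that $X\in W=L[G_\delta]$. By Theorem \ref{onto}, the set $2^\omega\cap W$ is a Borel image of $2^\omega\cap L$, so it is $\mathbf\Sigma^1_2$ in $L[G]$. It follows that
\[A=\big\{z=\langle x,c\rangle\in2^\omega\cap W:(\HC^W,\in,\emptyset)\models\neg\theta_n(\langle z,x\rangle,c)\big\}\]
is projective in $L[G]$. Note that $A\in W$. Let $g=g_{r_\delta}$ and $C=g^{-1}[A]$.

Suppose that $C$ agrees with a $\mathbf\Pi^1_n$ set $D$ on $X$, and work in $W$. Some $p\in\PP_{\omega_2}$ forces that $\dot D$ is $\mathbf\Pi^1_n$ and that $x\in\dot D\leftrightarrow\dot g(x)\in\check A$ for all $x\in\check X$, where $\dot g$ is now added by the first coordinate. Apply Theorem \ref{definable} to a name for the $\mathbf\Pi^1_n$ set
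\[\{\langle z,x\rangle:\dot g(x)\neq z\text{ or }x\in\dot D\}\]
to obtain $a\leq p$ and $c$. Take a condition $q\leq a$ and some $x\in X$ which is free for $q(0)$. By Lemma \ref{free}, for every $z\in 2^\omega$ some extension of $a$ forces $\dot g(x)=z$. Therefore $z\in A$ if and only if $a$ forces ``$\dot g(x)\neq z$ or $x\in\dot D$'', that is, if and only if $\theta_n(\langle z,x\rangle,c)$ holds. For $z=\langle x,c\rangle$ this is a contradiction.
\end{proof}

To prove Theorem \ref{definable} we replace conditions by Borel sets, as is customary for definable iterations \cite{Za08}. The first lemma is a variant of the basic lemma on iterated Suslin proper forcing of Judah--Shelah \cite{JS88} and Goldstern--Judah \cite{GJ92}. We include the proof since we need to omit coordinates on both sides. Increasing maps are always strictly increasing.

\begin{lemma}\label{lifting}
Let $M$ be a candidate, $\mu\in M$ an ordinal and $p\in\PP_\mu^M$. Let $J\subseteq\mu$ and let $e:J\to\lambda$ be increasing. Then some condition in $\PP_\lambda$ forces that there is an $M$-generic filter on $\PP^M_\mu$ which contains $p$ and whose $\xi$-th generic real is $r_{e(\xi)}$ for every $\xi\in J$.
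\end{lemma}

\begin{proof}
For $\xi\leq\mu$ let $\lambda_\xi=\sup\{e(\eta)+1:\eta\in J\cap\xi\}$. A {\em $\xi$-pair} consists of $q\in\PP_{\lambda_\xi}$ and a $\PP_{\lambda_\xi}$-name $\dot K$ which $q$ forces to be an $M$-generic filter on $\PP_\xi^M$ with the required reals at $J\cap\xi$. We prove the following by induction on $\zeta\leq\mu$. Suppose that $\xi\leq\zeta$, that $(q,\dot K)$ is a $\xi$-pair, and that $\dot p$ is a $\PP_{\lambda_\xi}$-name such that $q$ forces $\dot p\in\PP^M_\zeta$ and $\dot p\res\xi\in\dot K$. Then there is a $\zeta$-pair $(q',\dot K')$ such that $q'\res\lambda_\xi=q$ and $q'$ forces $\dot K'\res\xi=\dot K$ and $\dot p\in\dot K'$. The lemma is the case $\xi=0$, $\zeta=\mu$.

At a successor step we may assume that $\zeta=\xi+1$. In the extension by $\PP_{\lambda_\xi}$, apply Lemma \ref{candidate} to the candidate $M[K]$ and the tree $p(\xi)^K$, obtaining $S$. If $\xi\in J$, extend $q$ by placing a name for $S$ at the coordinate $e(\xi)$, and extend $K$ using $r_{e(\xi)}$. If $\xi\notin J$, let $q'=q$ and extend $K$ using any branch of $S$.

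If $\zeta$ is a limit, choose $\xi=\xi_0<\xi_1<\cdots$ cofinal in $\zeta$ and list the dense subsets of $\PP_\zeta^M$ in $M$ as $D_0,D_1,\dots$. Start with $(q_0,\dot K_0,\dot p_0)=(q,\dot K,\dot p)$. By genericity of $\dot K_n$ there is a name $\dot p_{n+1}$ for an extension of $\dot p_n$ in $D_n$ with $\dot p_{n+1}\res\xi_n\in\dot K_n$. The induction hypothesis, applied to $\dot p_{n+1}\res\xi_{n+1}$, gives a $\xi_{n+1}$-pair $(q_{n+1},\dot K_{n+1})$. Let $q'=\bigcup_nq_n$ and let $\dot K'$ name the filter generated by the $\dot p_n$. Then $q'$ forces that $\dot K'$ is $M$-generic and that $\dot K'\res\xi_n\subseteq\dot K_n$. Equality follows because both filters are generic.
\end{proof}

Let $\gamma<\omega_1$ and let $B\subseteq\Omega^\gamma$ be Borel. For an increasing map $e:\gamma\to\lambda$ put
\[[e,B]=\bv{\bar r\circ e\in B}\in\BB_\lambda.\]
Call $B$ {\em positive} if some candidate, in which $\gamma$ is countable and $B$ has a code, satisfies that $[\bar e,B]\neq0$ in $\BB_\mu$ for some ordinal $\mu$ and some increasing $\bar e:\gamma\to\mu$. This notion is definable over $(\HC,\in)$.

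\begin{lemma}\label{positive}
For every $\lambda$ and every increasing $e:\gamma\to\lambda$, we have $[e,B]\neq0$ if and only if $B$ is positive.
\end{lemma}

\begin{proof}
For the forward direction take the transitive collapse of a countable elementary submodel. For the converse apply Lemma \ref{lifting} to a condition of the candidate below $[\bar e,B]$ and to the map $e\circ\bar e^{-1}$.
\end{proof}

\begin{lemma}\label{reading}
Let $a\in\BB_\lambda$ be nonzero, let $I\subseteq\lambda$ be countable and let $\dot x$ name an element of $2^\omega$. There are $\gamma<\omega_1$, an increasing $e:\gamma\to\lambda$ whose range contains $I$, a positive $B\subseteq\Omega^\gamma$ and a Borel function $f:\Omega^\gamma\to2^\omega$ such that
\[[e,B]\leq a\wedge\bv{\dot x=f(\bar r\circ e)}.\]
\end{lemma}

\begin{proof}
Take a condition $p\leq a$ and a countable elementary submodel $N$ containing $p$, $\lambda$, $I$ and $\dot x$. Let $\pi:N\to M$ be the transitive collapse, $\gamma=\pi(\lambda)$ and $e=\pi^{-1}\res\gamma$. The $M$-generic filters $K\subseteq\PP_\gamma^M$ containing $\pi(p)$ form a Borel set. The map sending $K$ to its generic sequence is Borel, and it is injective by (a). Hence its range $B$ is Borel, and so is the function $f$ which sends the generic sequence of $K$ to $\pi(\dot x)^K$ and is constant outside $B$. By Shoenfield absoluteness these descriptions of $B$ and $f$ remain valid in generic extensions. Lemmas \ref{lifting} and \ref{positive} show that $B$ is positive.

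Suppose that $G$ is generic and that $\bar r\circ e\in B$, as witnessed by $K$. We show by induction on $\alpha\in N\cap(\lambda+1)$ that for $q\in N\cap\PP_\alpha$ we have $q\in G_\alpha$ if and only if $\pi(q)\in K\res\pi(\alpha)$. Let $\beta$ be in the support of $q$, so that $\beta\in N\cap\alpha$. For $s\in H^{<\omega}$, some condition in $K\res\pi(\beta)$ decides whether $s\in\pi(q(\beta))$. Its preimage is in $G_\beta$ and decides $s\in q(\beta)$ in the same way. So the two names evaluate to the same tree, and the claim follows from (a). In particular $p\in G$, and the same reasoning gives $\dot x^G=\pi(\dot x)^K=f(\bar r\circ e)$.
\end{proof}

The maps $e$ into $\omega_2$ need not belong to $\HC$, so we next replace $\omega_2$ by a smaller ordinal. For ordinals $\alpha,\beta$, consider the Ehrenfeucht--Fra\"iss\'e game on $(\alpha,<)$ and $(\beta,<)$ in which each move is a countable sequence of elements. Write $\alpha\equiv_n\beta$ if the second player has a winning strategy in the game with $n$ rounds. By playing in each summand separately, one sees that $\equiv_n$ is preserved by countable ordered sums. Let $\kappa_n$ be the ordinal power $\omega_1^{n+1}$. Results like the next one go back to Kino \cite{Ki66} and Chang \cite{Ch68}.

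\begin{lemma}\label{ordinals}
For every $n<\omega$ we have $\omega_2\equiv_n\kappa_n$.
\end{lemma}

\begin{proof}
Call an ordinal {\em $n$-large} if it is a nonzero multiple $\kappa_n\cdot\mu$ and has uncountable cofinality. We show by induction that any two $n$-large ordinals are $\equiv_n$-equivalent. This is trivial for $n=0$.

Assume it for $n$. Then every ordinal is $\equiv_n$-equivalent to one below $\kappa_{n+1}$. Indeed, write it as $\kappa_n\cdot\mu+\rho$ with $\rho<\kappa_n$. The first summand is zero, or $n$-large, or a sum of an $\omega$-sequence of $n$-large ordinals. So it can be replaced by $0$, $\kappa_n$ or $\kappa_n\cdot\omega$.

Now let $\alpha$ and $\beta$ be $(n+1)$-large, and let the first move be a countable subset of $\alpha$. It divides $\alpha$ into the chosen points and countably many intervals. The last interval is a nonempty final segment of $\alpha$, so its order type is $n$-large. Replace each of the other intervals by an $\equiv_n$-equivalent ordinal below $\kappa_{n+1}$. Together with the points, these add up to some $\sigma<\kappa_{n+1}$, and $\beta=\sigma+\beta$. This gives a response in $\beta$ for which all corresponding intervals are $\equiv_n$-equivalent, and the second player wins by playing in each of them separately.
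\end{proof}

\begin{proof}[Proof of Theorem \ref{definable}]
Let $e:\gamma\to\lambda$ be increasing with $\gamma$ countable, let $B\subseteq\Omega^\gamma$ be Borel, and let $E$ be a description of a $\Gamma_n(X)$ subset of $\Omega^\gamma$. Write $F^\lambda_n(e,B,E)$ for the statement
\[[e,B]\leq\bv{\bar r\circ e\in E},\]
where $E$ is interpreted in the extension. By Lemma \ref{positive}, $F_0^\lambda(e,B,E)$ holds exactly when $B\setminus E$ is not positive.

Suppose that $E$ describes $\{t:\forall\bar x\in X^m\,\forall w\ (t,\bar x,w)\notin E'\}$. We claim that $F^\lambda_{n+1}(e,B,E)$ fails if and only if there are
\begin{enumerate}
\item a tuple $\bar x\in X^m$,
\item a countable $\gamma'$ and increasing maps $i:\gamma\to\gamma'$ and $e':\gamma'\to\lambda$ with $e'\circ i=e$,
\item a positive $B'\subseteq\{t\in\Omega^{\gamma'}:t\circ i\in B\}$ and a Borel $f:\Omega^{\gamma'}\to2^\omega$,
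\end{enumerate}
such that
\[F^\lambda_n\big(e',B',\{t:(t\circ i,\bar x,f(t))\in E'\}\big).\]
Given such objects, $[e',B']$ is a nonzero element below $[e,B]$ which forces $\bar r\circ e\notin E$. Conversely, if $F^\lambda_{n+1}(e,B,E)$ fails, then some nonzero $a\leq[e,B]$ forces $(\bar r\circ e,\bar x,\dot w)\in E'$ for a particular $\bar x\in X^m$ and a name $\dot w$. Lemma \ref{reading}, applied to $a$, the range of $e$ and $\dot w$, provides $e'$, $B'$ and $f$. Intersecting $B'$ with $\{t:t\circ i\in B\}$ does not change $[e',B']$, so the claim holds.

In this recursion $\lambda$ is involved only in the choice of $e'$. Hence, by induction on $n$, if the second player can survive $n$ further rounds on $\lambda$ and $\lambda^*$ from the position $(e,e^*)$, then
\[F_n^\lambda(e,B,E)\quad\Longleftrightarrow\quad F_n^{\lambda^*}(e^*,B,E).\]
By Lemma \ref{ordinals}, for $\lambda=\omega_2$ and $\lambda^*=\kappa_{n+1}$ every $e$ has such a partner $e^*$. Represent $\kappa_{n+1}$ by the $(n+2)$-tuples of countable ordinals in lexicographic order. Then all quantifiers in the recursion range over $\HC$, and so $F_n^{\kappa_{n+1}}$ is defined over $(\HC,\in,X)$ by a formula which depends only on $n$.

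Finally let $p$ and $\dot D$ be given. After extending $p$ we may assume that it decides the block lengths in a description of $\dot D$, as well as a countable bound on the rank of its Borel matrix. That matrix is then a section of a universal Borel set coded in the ground model. So there are a ground model description $U$ of a $\Gamma_n(X)$ set and a name $\dot w$ for a real such that $p$ forces $\dot D=\{z:(\dot w,z)\in U\}$. Take $e$, $B$ and $f$ as in Lemma \ref{reading} for $p$ and $\dot w$, and let $a=[e,B]$. Then
\[a\Vdash\check z\in\dot D\quad\Longleftrightarrow\quad F_n^{\kappa_{n+1}}\big(e^*,B,\{t:(f(t),z)\in U\}\big).\]
Let $c$ code $(e^*,B,f,U)$ and let $\theta_n(z,c)$ express the right-hand side.
\end{proof}

\section{Sets of Size Continuum}\label{SectLarge}

A set of size $\aleph_2$ does not belong to any intermediate model, so the preceding argument does not apply to it. For such sets we prove the following.

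\begin{theorem}\label{large}
Assume $\CH$. In any generic extension by $\PP_{\omega_2}$, for every $X\subseteq2^\omega$ of size $\aleph_2$ there is a Borel function $f:2^\omega\to2^\omega$ with $f[X]=2^\omega$.
\end{theorem}

This is the last ingredient of our first main theorem.

\begin{proof}[Proof of Main Theorem \ref{Main1}]
By Corollary \ref{small} we may assume that $X\subseteq2^\omega$ has size $\aleph_2$. Work in the extension and fix $n$. The relation ``$c$ codes a description of a $\Gamma_n(X)$ set containing $x$'' is definable over $(\HC,\in,X)$. By Theorem \ref{large} we may apply Lemma \ref{diagonal} to a formula defining it. This gives an $X$-projective subset of $X$ which is not $\Pi^X_n$. The assertion about orders follows since $\Sigma^X_n\subseteq\Pi^X_{n+1}$.
\end{proof}

Theorem \ref{large} rests on the fact that every new real can be made to encode any prescribed old real by means of a single Borel function. We isolate the required kind of fusion in a game. All measures on Boolean algebras below are nonnegative and finitely additive.

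\begin{definition}
Let $\BB$ be a complete Boolean algebra, $a\in\BB$ nonzero and $\Lambda\in\omega^\omega$. In round $n<\omega$ of the game $\mathcal G(\BB,a,\Lambda)$, player I plays a measure $m_n$ on $\BB$ of total mass at most $\Lambda(n)$ and an ultrafilter $u_n$ on $\BB$. Player II answers with $b_n,c_n\in\BB$ such that
\[m_n(b_n)<1\qquad\text{and}\qquad c_n\in u_n.\]
Player I wins if some nonzero element below $a$ forces that $b_n\notin\dot G$ for all $n$ and that $c_n\in\dot G$ for infinitely many $n$. We call $\BB$ {\em tame} if there is $\Lambda$ such that I has a winning strategy in $\mathcal G(\BB,a,\Lambda)$ for every nonzero $a$.
\end{definition}

We start with the consequence of tameness that motivates the definition.

\begin{lemma}\label{steering}
Suppose that $\BB$ is tame and that $a\neq0$ forces $\dot x\in2^\omega\setminus V$. Then there is a Borel function $f:2^\omega\to2^\omega$ such that $a\wedge\bv{f(\dot x)=\check y}\neq0$ for every $y\in2^\omega$.
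\end{lemma}

\begin{proof}
Fix a winning strategy below $a$. A {\em state} consists of a partial run following the strategy and ending with a move $(m,u)$ of player I, a clopen set $W\subseteq2^\omega$, and a finite set $E\subseteq2^\omega\setminus W$, subject to the two requirements below. Let $z$ be the unique point such that $\bv{\dot x\in C}\in u$ for all clopen $C\ni z$; we call it the {\em centre} of the state. Let $\nu$ be the finite Borel measure on $2^\omega$ with $\nu(C)=m(\bv{\dot x\in C\setminus W})$ for clopen $C$. We require that
\begin{enumerate}
\item $z\in W\cup E$, and
\item $\nu(A)<1$ for every finite set $A$ disjoint from $E$.
\end{enumerate}
For any run and any $W$ there is such an $E$: take enough of the atoms of $\nu$, all of which lie outside $W$, and add $z$ if $z\notin W$.

At the beginning of stage $k$ we have one state for each $w\in2^k$, with sets $W_w$ and $E_w$. At stage $0$ we use the first move of the strategy and $W=\emptyset$. During stage $k$ the states are processed one at a time, in lexicographic order. To process $w$, use (2) to choose a clopen set
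\[C_w\supseteq\bigcup_{v\in2^k}E_v\setminus E_w\qquad\text{with}\qquad\nu(C_w)<1,\]
where $\nu$ belongs to the state of $w$ and all sets have their current values. Choose also a clopen neighbourhood $O_w$ of the centre $z_w$ of this state, of diameter at most $2^{-k}$, which is contained in every current $W_v$, $v\in2^k$, that contains $z_w$. Let II play
\[b=\bv{\dot x\in C_w\setminus W_w},\qquad c=\bv{\dot x\in O_w}.\]
Append the reply of the strategy, replace $W_w$ by $W_w\cup C_w$, and choose a new $E_w$. At the end of the stage give a copy of the state of $w$ to each of $w^\frown0$ and $w^\frown1$.

Let $Z$ be the countable set of all the points $z_w$, and for $y\in2^\omega$ let $W^y=\bigcup_kC_{y\res k}$. Define a Borel relation by
\[R(x,y)\quad\Longleftrightarrow\quad x\notin Z\cup W^y\text{ and }x\in O_{y\res k}\text{ for infinitely many }k.\]
Each $y\in2^\omega$ determines a run won by I. As $\dot x$ is forced to lie outside $Z$, some nonzero element below $a$ forces $R(\dot x,\check y)$.

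We claim that for each $x$ there is at most one $y$ with $R(x,y)$. Suppose that $R(x,y)$ and $R(x,y')$ hold and $y\res k_0\neq y'\res k_0$. From stage $k_0$ on, the states along $y$ and along $y'$ are processed alternately. Denote their current finite sets by $E$ and $E'$. When the first of them is processed, $E'\setminus E$ is put into its clopen set, and the new $E$ is disjoint from that set. The same holds with the roles reversed. Therefore $E\cap E'$ never grows, and it stays inside a fixed finite set $F$.

Let $k>k_0$ and $z=z_{y\res k}$. The state along $y'$ was processed while the state with centre $z$ was current along $y$. By (1), at that moment $z$ was already in the clopen set along $y$, or it was in $E\setminus E'$ and was put into the clopen set along $y'$, or it was in $E\cap E'$. So by the choice of $O_{y\res k}$, either $O_{y\res k}\subseteq W^y\cup W^{y'}$ or $z\in F$. Since $x\notin W^y\cup W^{y'}$, it follows that $x$ is arbitrarily close to the finite set $F\cap Z$. Hence $x\in Z$, a contradiction.

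Thus $R$ is the graph of a partial function. By the Luzin--Suslin theorem its domain is Borel, so it extends to a total Borel function $f$. The inclusion of $R$ in the graph of $f$ is absolute, and so $f$ is as required.
\end{proof}

\begin{lemma}\label{onestep}
The completion of $\LL$ is tame.
\end{lemma}

\begin{proof}
By Lemma \ref{pure}, for each condition $S$ the elements of the completion which lie above no pure extension of $S$ form a proper ideal. Fix an ultrafilter $u(S)$ disjoint from it. Every element of $u(S)$ then lies above a pure extension of $S$.

Player I starts with a condition $T^0\leq a$. Before round $n$ she has a pure extension $T^n$ of $T^0$ and a finite set of {\em frozen} nodes of $T^n$, closed under passing to shorter nodes. She also has at most $2n+1$ {\em promises}. A promise is a pair $(s,\rho)$, where $s$ is frozen and $\rho$ is a finitely additive probability measure on $\mathcal P(H)$ which, at the time the promise is made, concentrates on the successor set of $s$.

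Whenever a node $s$ is frozen, with current successor set $Y$, she chooses $\delta_s>0$ and a nonprincipal ultrafilter on $\omega$ containing $\{\ell:|Y\cap H_\ell|\geq\delta_s|H_\ell|\}$. She then makes the promise $(s,\rho_s)$, where $\rho_s(A)$ is the limit of $|A\cap Y\cap H_\ell|/|Y\cap H_\ell|$ along that ultrafilter. Initially only the stem is frozen.

Let $\partial_n$ be the set of unfrozen nodes of $T^n$ whose immediate predecessor is frozen, and let $t_n$ be its first element in a fixed enumeration of $H^{<\omega}$ in type $\omega$. Player I plays $u_n=u(T^n_{t_n})$ and
\[m_n(b)=2^{n+2}\sum_{(s,\rho)}\rho\big(\{h:s^\frown h\in\partial_n\text{ and }b\in u(T^n_{s^\frown h})\}\big),\]
where the sum is over all current promises. The total mass is at most $2^{n+2}(2n+1)$.

Given the answer $(b_n,c_n)$, she treats each $t\in\partial_n$ as follows. If $b_n\in u(T^n_t)$, she deletes $t$ and its extensions. Otherwise she replaces $T^n_t$ by a pure extension below $\neg b_n$, and if $t=t_n$ she takes this extension below $c_n$ as well. Call the result $T^{n+1}$. For each promise $(s,\rho)$ the deleted successors of $s$ have $\rho$-measure less than $2^{-n-2}$. So at every finite stage the remaining successors have $\rho$-measure greater than $1/2$. Applied to $\rho_s$, this shows that for every frozen $s$ there are infinitely many $\ell$ with
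\begin{equation}\label{block}
|\suc_{T^{n+1}}(s)\cap H_\ell|\geq\tfrac12\delta_s|H_\ell|.
\end{equation}
In particular $T^{n+1}$ is a condition. Every branch of it meets $\partial_n$, so $T^{n+1}\leq\neg b_n$. To finish the round, she freezes $t_n$ if it was not deleted. She then selects one frozen node $s$ and some $\ell\geq n$ satisfying \eqref{block}, and promises the uniform measure on $\suc_{T^{n+1}}(s)\cap H_\ell$. The selections are arranged so that each frozen node is selected infinitely often.

Let $T=\bigcap_nT^n$. Every node of $T$ is eventually frozen. Otherwise a minimal counterexample would lie in $\partial_n$ for all large $n$, which is impossible as the nodes $t_n$ are distinct. A frozen node $s$ keeps at least half of each finite set promised for it, so $d(\suc_T(s))\geq\delta_s/4$. Hence $T$ is a condition, and it lies below $a$ and every $\neg b_n$. Each node of $T$ other than the stem equals some $t_n$, and then $T_{t_n}\leq c_n$. So $T$ forces that $c_n\in\dot G$ for infinitely many $n$.
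\end{proof}

In order to iterate we need a bound on the masses which does not depend on the algebra.

\begin{lemma}\label{normal}
If $\BB$ is tame, then $\Lambda_*(n)=4^{n+1}$ witnesses this.
\end{lemma}

\begin{proof}
Let $\Lambda$ be any witness and choose $0<n_0<n_1<\cdots$ with $\Lambda(j)\leq2^{n_j}$. In the rounds $n<n_0$ player I plays a fixed ultrafilter containing $a$, together with its $\{0,1\}$-valued measure. Then $a'=a\wedge\bigwedge_{n<n_0}\neg b_n$ is nonzero. She now follows a winning strategy in an auxiliary run of $\mathcal G(\BB,a',\Lambda)$. If its $j$-th move is $(m,u)$, she plays $(2^{n+1}m,u)$ in all rounds $n\in[n_j,n_{j+1})$. As the auxiliary answer she uses the join of the $b_n$ and the meet of the $c_n$ from these rounds. This is legal because $m(b_n)<2^{-n-1}$. Any element witnessing a win in the auxiliary run witnesses one in the actual run.
\end{proof}

The next proof integrates names for finitely additive measures, a device familiar from finite support iterations such as \cite{Sh00}.

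\begin{lemma}\label{iteration}
For every $\gamma<\omega_1$ the algebra $\BB_\gamma$ is tame.
\end{lemma}

\begin{proof}
We argue by induction on $\gamma$, simultaneously for all generic extensions. The case $\gamma=0$ is trivial and $\gamma=1$ is Lemma \ref{onestep}. For $\gamma\geq2$ choose $0=\beta_0\leq\beta_1\leq\cdots$ with supremum $\gamma$ such that each interval $[\beta_k,\beta_{k+1})$ has order type less than $\gamma$. If $\gamma$ is a successor, this sequence is eventually constant. Put $\BB=\BB_\gamma$ and $\Alg_k=\BB_{\beta_k}\subseteq\BB$, and in this proof write $G_k$ for the generic filter on $\Alg_k$.

By (b), the induction hypothesis and Lemma \ref{normal}, in $V[G_k]$ the algebra $\Alg_{k+1}/G_k$ is tame with bound $\Lambda_*$. Fix names for winning strategies. We regard measures and ultrafilters on this quotient as defined on $\Alg_{k+1}$. Fix also a condition $p\leq a$. Player I will run one auxiliary game for each $k$, and a game will advance only in rounds in which all earlier ones succeed.\smallskip

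\noindent\underline{The data}. Before round $n$ she has an $\Alg_n$-name for a condition $p_n\in\PP_\gamma$ with $p_n\res\beta_n\in G_n$, where $p_0=p$. For each $k<n$ she has an $\Alg_k$-name for the state of {\em level} $k$. This state includes an element $a_k\in\Alg_{k+1}$ which is nonzero modulo $G_k$, and the level is either {\em waiting} or {\em active}. An active level also carries a partial run of $\mathcal G(\Alg_{k+1}/G_k,a_k,\Lambda_*)$ which follows the strategy and ends with a move of I, and a {\em pending} element of $\Alg_{k+1}$.\smallskip

\noindent\underline{The move}. For $k<n$ define a pair $(m^k,u^k)$ in $V[G_k]$ as follows. If level $k$ is waiting, let $u^k$ be an ultrafilter on the quotient containing $a_k$, and let $m^k$ be its $\{0,1\}$-valued measure. If the level is active and its run ends with $(m,u)$, let $(m^k,u^k)=(2^{n+1}m,u)$.

In $V[G_n]$ choose an ultrafilter $v^n$ on the ground model algebra $\BB$ containing $G_n\cup\{p_n\}$, and let $\mu^n$ be its $\{0,1\}$-valued measure. By downward recursion define in $V[G_k]$ a measure and an ultrafilter on $\BB$ by
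\[\mu^k(b)=\int\dot\mu^{k+1}(b)\,dm^k,\qquad v^k=\{c\in\BB:\bv{c\in\dot v^{k+1}}\in u^k\}.\]
Here $\dot\mu^{k+1}(b)$ is an $\Alg_{k+1}$-name for a real in a fixed bounded interval. It corresponds to a continuous function on the Stone space of $\Alg_{k+1}$, and the integral is defined by uniform approximation with simple functions. Player I plays $(\mu^0,v^0)$. An auxiliary run will advance at most once per round, so each $m^k$ has mass at most $8^{n+1}$. Thus $\mu^0$ has mass at most $8^{n(n+1)}$, a bound independent of $a$.\smallskip

\noindent\underline{The update}. Given the answer $(b_n,c_n)$, define elements of $\Alg_k$, for $k\leq n$, by
\[b_n^k=\bv{\dot\mu^k(b_n)\geq1},\qquad c_n^k=\bv{c_n\in\dot v^k}.\]
Then $b^0_n=0$ and $c^0_n=1$. For $k<n$, Markov's inequality and the definition of $v^k$ show that in $V[G_k]$,
\begin{equation}\label{descend}
b_n^k\notin G_k\ \Longrightarrow\ m^k(b_n^{k+1})<1,\qquad\quad c^k_n\in G_k\ \Longrightarrow\ c_n^{k+1}\in u^k.
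\end{equation}
Each level $k<n$ is updated in $V[G_k]$ as follows.
\begin{itemize}
\item Suppose that it is waiting. If $b^k_n\notin G_k$, intersect $a_k$ with $\neg b_n^{k+1}$. If $c_n^k\in G_k$, intersect $a_k$ with $c_n^{k+1}$. By \eqref{descend} the new $a_k$ is still in $u^k$. If $c^k_n\in G_k$ and all levels below $k$ were active at the start of this round, then level $k$ becomes active. It starts a run below the new $a_k$, with pending element $0$.
\item Suppose that it is active. If $b^k_n\notin G_k$, join $b_n^{k+1}$ to the pending element. Then, if $c^k_n\in G_k$, let II play the pending element and $c_n^{k+1}$ in the auxiliary run, append the reply of the strategy, and reset the pending element to $0$. This move of II is legal by \eqref{descend}, since $\sum_n2^{-n-1}\leq1$.
\end{itemize}
It remains to create level $n$. In $V[G_n]$ we have $\neg b_n\in v^n$ if $b^n_n\notin G_n$, and $c_n\in v^n$ if $c^n_n\in G_n$. So there is a condition $p'\leq p_n$ with $p'\res\beta_n\in G_n$ such that
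\begin{equation}\label{tail}
b^n_n\notin G_n\ \Longrightarrow\ p'\leq\neg b_n,\qquad\quad c^n_n\in G_n\ \Longrightarrow\ p'\leq c_n.
\end{equation}
Level $n$ starts out waiting, with $a_n=p'\res\beta_{n+1}$. Let $p_{n+1}=p'$ if this element is in $G_{n+1}$, and let $p_{n+1}$ be trivial otherwise.\smallskip

\noindent\underline{The verification}. After the run is complete we construct $q_k\in\PP_{\beta_k}$, with $q_{k+1}\res\beta_k=q_k$, such that $q_k$ forces:
\begin{enumerate}
\item[(i)] $b^k_n\notin G_k$ for all $n\geq k$;
\item[(ii)] $c^k_n\in G_k$ for infinitely many $n$;
\item[(iii)] each level $j<k$ eventually becomes active, and all values taken by $a_j$ lie in $G_k$.
\end{enumerate}
This is trivial for $k=0$. Suppose that $q_k\in G_k$. By (ii) and (iii), level $k$ becomes active and its auxiliary run is infinite. By (i) and (ii), each $b_n^{k+1}$ with $n>k$ is either removed from $a_k$ or included in a move of II in that run. The run is won by I. So some condition of the quotient below the final value of $a_k$ forces (i)--(iii) for $k+1$. Let $q_{k+1}$ be $q_k$ followed by a name for such a condition. Since $\gamma$ is countable, supports impose no restriction here.

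Let $G$ be generic and contain $q=\bigcup_kq_k$. By (iii) the conditions $p_n$ form a decreasing sequence, and $p_n\res\beta_n\in G$ for all $n$. By (a) they all belong to $G$, and in particular $p\in G$. By (i) and \eqref{tail}, no $b_n$ is in $G$. Finally, given $k$, let $n>k$ be the round in which level $k$ becomes active. Then $c^k_n\in G$, and all levels $j$ with $k\leq j<n$ were waiting at the start of that round. For such $j$, if $c_n^j\in G$ then $a_j$ was intersected with $c_n^{j+1}$, so $c_n^{j+1}\in G$ by (iii). Hence $c^n_n\in G$, and $c_n\in G$ by \eqref{tail}. As $k$ was arbitrary, $q$ witnesses that I wins.
\end{proof}

The Borel presentation of \S\ref{SectDef} now carries Lemma \ref{steering} over to the full iteration.

\begin{lemma}\label{longsteering}
If $p\in\PP_{\omega_2}$ forces $\dot x\in2^\omega\setminus V$, then there is a Borel function $f:2^\omega\to2^\omega$ such that for every $y\in2^\omega$ some extension of $p$ forces $f(\dot x)=\check y$.
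\end{lemma}

\begin{proof}
By Lemma \ref{reading} there are $e:\gamma\to\omega_2$, a positive $B\subseteq\Omega^\gamma$ and a Borel function $f_0$ such that $[e,B]\leq p$ and $[e,B]$ forces $\dot x=f_0(\bar r\circ e)$. By Lemma \ref{positive}, no set of the form $B\cap f_0^{-1}\{z\}$ is positive. The same lemma, applied to the identity map on $\gamma$, shows that $[\mathrm{id},B]$ is a nonzero element of $\BB_\gamma$ which forces $f_0(\bar r)\notin V$. By Lemmas \ref{iteration} and \ref{steering} there is a Borel function $f$ such that $B_y=B\cap(f\circ f_0)^{-1}\{y\}$ is positive for every $y$. Then $[e,B_y]$ is nonzero, lies below $p$, and forces $f(\dot x)=\check y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Suppose that $X\in V[G]$ is a counterexample. For each code $c$ of a Borel function $f_c:2^\omega\to2^\omega$ choose $y(c)\in2^\omega\setminus f_c[X]$, and fix a name for this assignment. For each $\alpha<\omega_2$ the model $V[G_\alpha]$ has $\aleph_1$ reals. So by the $\aleph_2$-cc there is $\alpha'<\omega_2$ such that the restriction of the assignment to $V[G_\alpha]$ has a $\PP_{\alpha'}$-name. Choose these ordinals and names in $V$, and let $\delta<\omega_2$ be an ordinal of cofinality $\omega_1$ closed under $\alpha\mapsto\alpha'$. By (c), the restriction of the assignment to $W=V[G_\delta]$ belongs to $W$.

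Since $W$ has only $\aleph_1$ reals, $X$ has an element outside $W$. So by (b) there are, in $W$, a condition $p\in\PP_{\omega_2}$ and a name $\dot x$ such that $p$ forces $\dot x\notin W$ and $f_c(\dot x)\neq y(c)$ for all codes $c\in W$. Apply Lemma \ref{longsteering} in $W$ and let $c$ code the resulting function. Then some extension of $p$ forces $f_c(\dot x)=y(c)$, which is a contradiction.
\end{proof}

\section{Concluding remarks}

We have seen that $\ZFC$ does not provide any uncountable space with a finite projective hierarchy. Our model has $2^{\aleph_0}=\aleph_2$, and the argument of \S\ref{SectLarge} relies on there being no Cohen reals over the intermediate models. We do not know whether either feature is necessary.

\begin{question}
Suppose that every uncountable separable metric space has projective order $\omega$. Can $2^{\aleph_0}>\aleph_2$ hold? Can the covering number of the meager ideal equal $2^{\aleph_0}$?
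\end{question}

The proof of Main Theorem \ref{Main2} loses a number of quantifiers, so it does not compare adjacent levels.

\begin{question}
In the model of Main Theorem \ref{Main2}, is it true that for every uncountable $X\subseteq2^\omega$ and every $n\geq1$, some $\mathbf\Sigma^1_n$ set differs on $X$ from all $\mathbf\Pi^1_n$ sets?
\end{question}

\end{document}
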